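\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\type}{type}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\CC{\mathbb C}
\def\DD{\mathbb D}
\def\RR{\mathbb R}
\def\BB{\mathcal B}
\def\HH{\mathcal H}
\def\KK{\mathcal K}
\def\MM{\mathcal M}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\eps{\varepsilon}

\begin{document}

\title[Ces\`aro operator]{A Beurling theorem for the Ces\`aro operator: invariant subspaces and cyclic vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The non-zero closed invariant subspaces of the Ces\`aro operator $\mathcal C$ on the Hardy space $H^2(\DD)$ are in one-to-one correspondence with pairs $(\nu,\tau)$. Here $\nu$ consists of a sequence in the right half-plane and a singular measure on its boundary, and $\tau$ is an exponential type, possibly infinite. The pairs which occur are determined by an area condition on a canonical product. This also describes all the invariant subspaces of the affine composition semigroup and of the weighted shift semigroup that Gallardo-Guti\'errez and Partington associated with $\mathcal C$. As applications, we characterize the cyclic vectors of $\mathcal C$, the zero sequences of the Kriete--Trutt space, and the invariant subspaces of $\mathcal C^*$ which are spanned by root vectors.
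\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The Ces\`aro operator replaces a sequence by the sequence of its arithmetic means. Applied to the Taylor coefficients of $f(z)=\sum_{k\ge0}a_kz^k$, it becomes
$$
\mathcal Cf(z)=\sum_{n=0}^\infty\frac{a_0+\dots+a_n}{n+1}\,z^n=\frac1z\int_0^z\frac{f(u)}{1-u}\,du,\qquad(z\in\DD),
$$
which is bounded on $H^2(\DD)$ by Hardy's inequality. Brown, Halmos and Shields \cite{BHS} showed that every point of $\DD$ is an eigenvalue of $I-\mathcal C^*$. Kriete and Trutt \cite{KT71} represented $I-\mathcal C$ as multiplication by $z$ on the closure of the polynomials in an $L^2$ space, and began the study of its invariant subspaces in \cite{KT74}.

\smallskip

Our starting point is the work of Gallardo-Guti\'errez and Partington \cite{GP}. They proved that the invariant subspaces of $\mathcal C^*$ are those of the semigroup of composition operators with symbols $\varphi_t(z)=e^{-t}z+1-e^{-t}$, $t\geq0$. They then transferred the problem to the right-shift semigroup on $L^2(\RR,e^{-2(e^u-1)}du)$, and used a theorem of Domar \cite{Do83} to find the invariant subspaces of $\mathcal C$ of finite codimension. With Ross \cite{GPR}, they determined the model spaces invariant under $\mathcal C$, together with the invariant subspaces which contain or are contained in one of them.

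\smallskip

For the continuous Ces\`aro operator on $L^2(0,1)$ the whole lattice is known; see \cite{BGRS1}. On $H^2(\DD)$ its description has remained open, as recently recorded by Liang \cite{Li}. The same is true of the cyclic vectors \cite{BGRS2} and of the zero sequences of the Kriete--Trutt space \cite{GPR}. These three problems are solved here.

\smallskip

In Section \ref{sec2} we describe the lattice. After a transform to the half-plane, an invariant subspace is determined by the common zeros of its elements, their common singular measure, and one number measuring growth at infinity. Unlike in Beurling's theorem, the zeros need not satisfy the Blaschke condition and the subspace need not contain a non-zero function of bounded type. The main step is a division theorem, Proposition \ref{division}.

\smallskip

In Section \ref{sec3} we return to the semigroups of \cite{GP}, and treat cyclic vectors and zero sequences. The criterion for zero sequences extends the completeness theorem of Fuchs \cite{Fu} from separated positive exponents to arbitrary complex ones. The cyclicity criterion has a close relative, for a different weighted Hardy space, in the work of Vinnitskii and Dilnyi \cite{VD, Di}. We deal only with the Hilbert space case, and make no claim about $H^p(\DD)$ for $p\ne2$.

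\smallskip

The rest of this section sets up the model and a factorization theorem. We always write $s=x+iy$ for a point of the right half-plane $\CC_+$ and $\zeta=\xi+i\eta$ for a point of its closure. The area of a set $A$ is $|A|$, and $D(s,r)$ is an open disc. The set of outer functions on $\CC_+$ of modulus at most $1$ is denoted by $\OO$. Standard facts on Hardy spaces and subharmonic functions may be found in \cite{Ga} and \cite{AG}.

\subsection{The Kriete--Trutt model in the half-plane}

For $f\in H^2(\DD)$ put
$$
\KK f(s)=\Gamma(s+\tfrac12)\,\big\langle f,(1-z)^{\bar s-1/2}\big\rangle=\Gamma(s+\tfrac12)\sum_{n=0}^\infty(-1)^n\binom{s-\frac12}{n}a_n,\qquad(s\in\CC_+).
$$
Apart from the gamma factor and a change of variable, this is the transform of \cite{KT71}. It is injective, and we give $\HH=\KK H^2(\DD)$ the norm that makes $\KK$ unitary. Since $\mathcal C^*(1-z)^\alpha=(1-z)^\alpha/(\alpha+1)$, we have
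$$
\KK\mathcal Cf(s)=\frac{\KK f(s)}{s+\frac12}.
$$
A closed subspace of $\HH$ will be called \emph{invariant} if it is invariant under multiplication by $1/(s+\frac12)$.

By Gauss's summation formula, the reproducing kernel of $\HH$ is
$$
\Gamma(s+\bar\lambda)=\int_\RR e^{su}e^{\bar\lambda u}\exp(-e^u)\,du .
$$
Hence $\HH$ consists of the functions $F(s)=\int_\RR h(u)e^{su}du$ for which $\|F\|^2=\int_\RR|h(u)|^2\exp(e^u)\,du$ is finite. Expanding $\exp(e^u)$ and using Plancherel's theorem gives a form of the Kriete--Trutt norm identity (see also \cite{MRR}):
\begin{equation}\label{norm}
\|F\|^2=\sum_{n=0}^\infty\frac1{2\pi\,n!}\int_\RR|F(\tfrac n2+iy)|^2\,dy=:\int|F|^2\,d\rho .
\end{equation}
By the Paley--Wiener theorem for strips, an analytic function $F$ on $\CC_+$ belongs to $\HH$ if and only if $\sup_{0<x\le X}\int|F(x+iy)|^2dy<\infty$ for every $X$ and the series \eqref{norm} converges. Set
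$$
\omega(x)=(2x/e)^x,\qquad(x>0).
$$
We shall use three consequences of this description.

\begin{enumerate}
\item[(H1)] Each $F\in\HH$ is the sum of a function in $H^2(\CC_+)$ and an entire function bounded on vertical strips (split the integral at $u=0$). Also $|F(s)|\le\Gamma(2x)^{1/2}\|F\|$. Thus $|F(s)|\le\|F\|$ for $x=1$ and, by Stirling's formula, $|F(s)|\le3\omega(x)\|F\|$ for $x\ge\frac14$.

\item[(H2)] Each $\phi\in H^\infty(\CC_+)$ multiplies $\HH$ with norm at most $\|\phi\|_\infty$. If $\phi_n\to\phi$ pointwise and boundedly, then $\phi_nF\to\phi F$ weakly. Every $\phi$ is such a limit of polynomials in $1/(s+\frac12)$, so invariant subspaces are invariant under $H^\infty(\CC_+)$.

\item[(H3)] Let $F$ be analytic on $\CC_+$ with $\sup_{0<x\le1/4}\int|F(x+iy)|^2dy<\infty$, and let $\eps>0$. If $\|F\|_{L^2(i\RR)}\le K$ and $|F(s)|\le Ke^{-\eps x}\omega(x)/|1+s|$ for $x\ge\frac14$, then $F\in\HH$ and $\|F\|\le C_\eps K$. Indeed, $\omega(n/2)^2\le n!$.
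\end{enumerate}

\subsection{Canonical factorization}

For an analytic function $F\not\equiv0$ on $\CC_+$ write
$$
U_F(s)=\frac{\log|F(s)|}{x}.
$$
Let $\BB$ be the class of those $F$ for which $U_F(s)\le C\log(2+|s|)$ on $\CC_+$ for some $C$, and let $\NN=\{F/O:F\in\BB,\ O\in\OO\}$. Both classes are closed under products.

If $F\in\HH$ and $0<\|F\|\le1$, let $O_F\in\OO$ have boundary modulus $\min(1,1/|F|)$ and $O_F(1)>0$. By (H1), $O_FF$ is bounded on the strip $0<x<1$, and its modulus is at most $1$ on both edges. So it is at most $1$ on the strip, and (H1) gives
\begin{equation}\label{normalize}
U_{O_FF}(s)\le1+\log(1+x),\qquad(s\in\CC_+).
\end{equation}
Therefore $O_FF\in\BB$ and $\HH\setminus\{0\}\subset\NN$. Moreover, for every non-zero $F\in\HH$,
\begin{equation}\label{dense}
O_{F/n}F\to F\ \text{ weakly},\qquad \tfrac1nO_{F/n}F\in\BB\quad(n\ge\|F\|).
\end{equation}

Let $\mathfrak M$ be the set of positive Radon measures $\mu$ on $\overline{\CC_+}$ with the following two properties. First, $\mu|_{\CC_+}=\sum_{\lambda\in\Lambda}2(\re\lambda)\,\delta_\lambda$ for a sequence $\Lambda$, in which repetitions are allowed. Second, the measure $dm_\mu=d\mu/(1+|\zeta|^2)$ satisfies
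$$
m_\mu(R):=m_\mu(\{|\zeta|\le R\})=O(\log R),\qquad(R\to\infty).
$$
Consider the kernels
$$
g(s,\zeta)=\frac12\int_{-1}^1\frac{d\theta}{x^2+\xi^2+2\theta x\xi+(y-\eta)^2},\qquad k(s,\zeta)=1-(1+|\zeta|^2)\,g(s,\zeta).
$$
Thus $2x\xi\,g(s,\zeta)=\log|(s+\bar\zeta)/(s-\zeta)|$ is the Green function of $\CC_+$, and $x\,g(s,i\eta)/\pi$ is the Poisson kernel. From $(|s|+|\zeta|)^{-2}\le g\le(|s|-|\zeta|)^{-2}$ we obtain
\begin{equation}\label{kbounds}
k(s,\zeta)\le\min\Big(1,\frac{2|s|}{|\zeta|}\Big),\qquad\text{and}\qquad k(s,\zeta)\ge-\frac{8(1+|s|)}{|\zeta|}\ \text{ if }|\zeta|\ge\max(1,2|s|).
\end{equation}

The next result is a case of the half-plane factorization of Nevanlinna and Govorov \cite{Go}. We prove it by passing to $\RR^4$, a device found in Kuran \cite{Ku} which will be needed twice more.

\begin{prop}\label{factorization}
\begin{enumerate}
\item[(a)] For each $\mu\in\mathfrak M$ there is $E_\mu\in\BB$, unique up to a unimodular constant, with
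$$
U_{E_\mu}(s)=\int k(s,\zeta)\,dm_\mu(\zeta).
$$
Its zero sequence is $\Lambda$. As $x\to0$, the measures $-\frac1\pi\log|E_\mu(x+iy)|\,dy$ tend vaguely to $\mu|_{i\RR}$. The non-tangential limits of $E_\mu$ exist almost everywhere, and $-\frac1\pi\log|E_\mu(iy)|$ is the density of the absolutely continuous part of $\mu|_{i\RR}$.
\item[(b)] Each $F\in\BB$ is a unimodular multiple of $e^{as}E_\mu$ for unique $a=a_F\in\RR$ and $\mu=\mu_F\in\mathfrak M$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $U=\int k\,dm_\mu$. Since $\int_{|\zeta|>R}|\zeta|^{-1}dm_\mu=O(R^{-1}\log R)$, the estimates \eqref{kbounds} give $U(s)\le C\log(2+|s|)$. They also show that, for $R\geq1$, the contribution of $|\zeta|>R$ to $xU$ is harmonic and $O(x)$ on $\CC_+\cap D(0,R/2)$. The remaining contribution is $m_\mu(R)x+\log|\phi_R|$, where $\phi_R\in H^\infty(\CC_+)$ has the zeros and the boundary measure prescribed by $\mu$ on $|\zeta|\le R$. All the assertions now follow from the corresponding facts for $H^\infty(\CC_+)$.

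(b) Define $u(X,y)=U_F(|X|+iy)$ for $X\in\RR^3\setminus\{0\}$ and $y\in\RR$. Then $\Delta u=x^{-1}\Delta\log|F|$, where $x=|X|$. So $u$ is subharmonic off the line $X=0$. This line is polar in $\RR^4$ and $u(p)\le C\log(2+|p|)$, so $u$ extends subharmonically to $\RR^4$. Let $\tilde\mu=\Delta u/4\pi^2$. The means of $u$ over the spheres $|p|=R$ and $|p|=1$ differ by $2\int_1^R\tilde\mu(\{|q|\le r\})\,r^{-3}dr$, which is therefore $O(\log R)$. It follows that $\int_{|q|\le R}(1+|q|^2)^{-1}d\tilde\mu=O(\log R)$. As in (a),
$$
v(p)=\int\Big(\frac1{1+|q|^2}-\frac1{|p-q|^2}\Big)\,d\tilde\mu(q)
$$
is subharmonic and at most $C\log(2+|p|)$, and $\Delta v=\Delta u$. Spherical means of subharmonic functions increase, so the means of $|u|$ and $|v|$ are $O(\log R)$. The harmonic function $u-v$ is thus a constant $a$.

Let $\mu$ be the image of $\tilde\mu$ under $(X,y)\mapsto|X|+iy$. A simple zero $\lambda$ of $F$ receives mass $2\re\lambda$, so $\mu\in\mathfrak M$. The measure $\tilde\mu$ is invariant under rotations of $X$, and the mean of $|p-q|^{-2}$ over these rotations is $g$. Hence $U_F=a+U_{E_\mu}$. Uniqueness follows from (a).
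\end{proof}

A \emph{divisor} is a measure $\nu\in\mathfrak M$ whose restriction $\sigma$ to $i\RR$ is singular. In this case $|E_\nu|=1$ almost everywhere on $i\RR$, and
$$
|E_\nu(s)|=\prod_{\lambda\in\Lambda}\Big|\frac{s-\lambda}{s+\bar\lambda}\Big|\,e^{2x\re\lambda/(1+|\lambda|^2)}\cdot\exp\int_{i\RR}\Big(\frac x{1+|\zeta|^2}-\frac x{|s-\zeta|^2}\Big)d\sigma(\zeta).
$$
For $F\in\BB$, the divisor $\nu_F$ is obtained from $\mu_F$ by deleting the absolutely continuous part on $i\RR$, and we put
$$
\type F=a_F+m_{\mu_F}(\infty)\in(-\infty,+\infty].
$$
Both $\nu_F$ and $\type F$ turn products into sums and vanish on $\OO$, so they extend to $\NN$. Non-zero functions in $H^\infty(\CC_+)$ or $H^2(\CC_+)$ have type at most $0$. We record two further facts.

\begin{enumerate}
\item[(F1)] If $F\in\BB$ has finite type, then $U_F=\type F-\int g\,d\mu_F\le\type F$. By Smirnov's theorem, a function $F\in\NN$ therefore lies in $e^{\tau s}H^2(\CC_+)$ if and only if $\type F\le\tau$ and $F\in L^2(i\RR)$.

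\item[(F2)] For $F\in\BB$ and a divisor $\nu$, the following are equivalent: $\nu_F\ge\nu$; $F/E_\nu\in\BB$; $F/E_\nu$ is analytic on $\CC_+$ and bounded near each point of $i\RR$. To see that the last condition implies the first, note that it gives $\mu_F-\nu\ge-C\,dy$ locally on $i\RR$, and take singular parts.
\end{enumerate}

\section{The invariant subspaces of the Ces\`aro operator}\label{sec2}

In this section we determine the lattice of $\mathcal C$. For a divisor $\nu$ and $\tau\in(-\infty,+\infty]$ let
$$
\MM(\nu,\tau)=\{0\}\cup\{F\in\HH\setminus\{0\}:\ \nu_F\ge\nu,\ \type(F/E_\nu)\le\tau\}.
$$
Thus $\MM(\nu,\infty)$ is defined by zeros and a singular measure alone, while (F1) gives
\begin{equation}\label{finitetau}
\MM(\nu,\tau)=\HH\cap e^{\tau s}E_\nu H^2(\CC_+),\qquad(\tau\in\RR).
\end{equation}
Call a measurable set $A\subset\CC_+$ \emph{thin} if
$$
\iint_A\frac{dx\,dy}{1+|s|^2}<\infty,
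$$
a condition which goes back to Beurling \cite{Be}. Vertical strips are thin, and sectors are not. The \emph{critical type} of $\nu$ is
\begin{equation}\label{critical}
\tau^*(\nu)=\sup\big\{c\in\RR:\ \{s\in\CC_+:e^{cx}|E_\nu(s)|>\omega(x)\}\text{ is thin}\big\}\in[-\infty,+\infty].
\end{equation}
A pair $(\nu,\tau)$ is \emph{admissible} if $\nu$ is a divisor and $-\infty<\tau\le\tau^*(\nu)$.

\begin{thm}\label{main}
The map $(\nu,\tau)\mapsto\KK^{-1}\MM(\nu,\tau)$ is a bijection from the admissible pairs onto the non-zero closed invariant subspaces of the Ces\`aro operator on $H^2(\DD)$. The pair corresponding to $\KK^{-1}M$ is
$$
\nu_M=\inf_{F\in M\setminus\{0\}}\nu_F,\qquad\tau_M=\sup_{F\in M\setminus\{0\}}\type(F/E_{\nu_M}),
$$
where the infimum is taken in the lattice of positive measures.
\end{thm}

The proof occupies the rest of the section. We begin with a regularization of $U_F$. For $F\in\BB$ put
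$$
g^*(s,\zeta)=\frac1{x^2+\xi^2+(y-\eta)^2},\qquad U_F^*(s)=a_F+\int\Big(\frac1{1+|\zeta|^2}-g^*(s,\zeta)\Big)d\mu_F(\zeta).
$$
Jensen's inequality gives $g^*\le g$. So $U_F^*$ is a continuous majorant of $U_F$. It is a non-decreasing function of $x$, and $U_{FG}^*=U_F^*+U_G^*$.

\begin{lem}\label{star}
There is an absolute constant $C_0$ such that $U_F^*(s)\le\log x+C_0$ for $x\ge1$, whenever $F\in\HH\cap\BB$ and $\|F\|\le1$.
\end{lem}

\begin{proof}
The probability density $\beta(p)=2\pi^{-2}(1+|p|^2)^{-3}$ on $\RR^4$ satisfies
$$
\int\frac{\beta(p)\,dp}{|p-q|^{2}}=\frac1{1+|q|^2},
$$
since both sides have the same Laplacian and vanish at infinity. Let $u=a+v$ be as in the proof of Proposition \ref{factorization}(b). Then
$$
U_F^*(x+iy)=\int u\big((0,y)+xp\big)\,\beta(p)\,dp .
$$
The order of integration may be changed because the positive part of the kernel defining $v(p)$ has $\tilde\mu$-integral $O(\log(2+|p|))$. As $F\in\BB$, we have $O_F=1$. So \eqref{normalize} bounds the last integral by $1+\log x+\int\log(1+|p|)\beta(p)\,dp$ when $x\ge1$.
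\end{proof}

\begin{lem}\label{closed}
Each $\MM(\nu,\tau)$ is a closed invariant subspace of $\HH$.
\end{lem}

\begin{proof}
For finite $\tau$ this follows from \eqref{finitetau}, because the $H^2(\CC_+)$ norm of $e^{-\tau s}F/E_\nu$ is controlled by the first term of \eqref{norm}. The set $\MM(\nu,\infty)$ is a linear space by (F2), and is clearly stable under $H^\infty(\CC_+)$. Suppose that $F_n\in\MM(\nu,\infty)$, $0<\|F_n\|\le1$ and $F_n\to F\ne0$. Put $G_n=O_{F_n}F_n$. For $x\le1$, Lemma \ref{star} gives
$$
U_{G_n/E_\nu}(s)\le U^*_{G_n/E_\nu}(1+iy)\le C_0-U^*_{E_\nu}(1+iy).
$$
Since $\log^+|F_n|\to\log^+|F|$ in $L^2(i\RR)$, we have $|G_n|\to|O_FF|$ pointwise. So $O_FF/E_\nu$ is bounded near each point of $i\RR$. It is analytic because $F_n\to F$ locally uniformly, and (F2) gives $\nu_F\ge\nu$.
\end{proof}

\subsection{Thin sets}

We need a weak-type inequality of the kind proved by Sj\"ogren \cite{Sj}. In the half-plane it has a short proof.

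\begin{lem}\label{weak}
If $\mu$ is a finite positive measure on $\overline{\CC_+}$ and $\alpha>0$, then
$$
\Big|\Big\{s\in\CC_+:\int g(s,\zeta)\,d\mu(\zeta)>\alpha\Big\}\Big|\le C\,\frac{\|\mu\|}\alpha ,
$$
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
We may take $\alpha=1$. Suppose first that $\mu$ is carried by $i\RR$ and has a smooth, compactly supported density $f$. The function $h=x\int g\,d\mu$ is harmonic with boundary values $\pi f$, and $\Omega=\{h>x\}$ is bounded. Let $v=(h-x)^+$. Integrating $\partial v/\partial x$ over $\CC_+$ gives $\iint_\Omega(h_x-1)=-\pi\|\mu\|$. Since $v=h$ on $i\RR$, Green's formula gives
$$
\iint_\Omega(|\nabla h|^2-h_x)=\iint_{\CC_+}\nabla v\cdot\nabla h=\iint_{\CC_+}|\nabla h|^2 .
$$
Hence $\iint_\Omega h_x\le0$ and $|\Omega|\le\pi\|\mu\|$. By approximation and Fatou's lemma, this holds for every finite positive measure on $i\RR$.

In general, $g(s,\zeta)\le g(s,i\eta)+(g-g^*)(s,\zeta)$. The first term has just been dealt with. The second is non-negative and vanishes if $\xi=0$. For $\xi>0$, its integral over $s\in\CC_+$ does not depend on $\zeta$, by translation and dilation. This integral is finite, since $g-g^*$ has a logarithmic singularity at $\zeta$ and is $O(|s|^{-4})$ at infinity. Chebyshev's inequality completes the proof.
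\end{proof}

Say that $A\subset\CC_+$ has \emph{density zero} if $\iint_{A\cap D(0,R)}(1+|s|^2)^{-1}dx\,dy=o(\log R)$.

\begin{lem}\label{lower}
Let $Q\in\BB$ and $c<\type Q$. Write $a=a_Q$, $\mu=\mu_Q$ and $m=m_\mu$.
\begin{enumerate}
\item[(a)] If $\type Q<\infty$, then $\{U_Q\le c\}$ is thin.
\item[(b)] If $\type Q=\infty$, then $b(R)=\int\frac R{R+|\zeta|}\,dm(\zeta)$ increases to infinity, and
$$
\big|\{s:R\le|s|\le4R,\ U_Q(s)\le a+\tfrac14b(R)\}\big|\le CR^3\,\frac{b'(R)}{b(R)},\qquad(R\ge4).
$$
\item[(c)] In both cases $\{U_Q\le c\}$ has density zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R\ge4$ and $R\le|s|\le4R$. Denote by $\mu_R$ the restriction of $\mu$ to $R/4<|\zeta|<8R$, and put $P_R=\int g\,d\mu_R$.

(a) For the other values of $\zeta$ we have $g(s,\zeta)\le C/(R^2+|\zeta|^2)$. By (F1) and dominated convergence, $U_Q\ge\type Q-P_R-o(1)$ as $R\to\infty$. By Lemma \ref{weak}, for large $R$ the part of $\{U_Q\le c\}$ in $R\le|s|\le4R$ has area at most $C\|\mu_R\|$. The sum of $\|\mu_R\|/R^2$ over $R=4^j$ is finite, which proves (a).

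(b) The first assertion follows by monotone convergence. Put $d(R)=\int_{|\zeta|>R/4}R|\zeta|^{-1}dm$. Then
$$
d(R)\le25R\,b'(R),\qquad b(R)\le m(R/4)+d(R),\qquad\|\mu_R\|\le CR^2d(R).
$$
We have $k(s,\zeta)\ge\frac12$ for $|\zeta|\le R/4$, and $k(s,\zeta)\ge-40R/|\zeta|$ for $|\zeta|\ge8R$ by \eqref{kbounds}. Therefore
$$
U_Q(s)\ge a+\tfrac12b(R)-41\,d(R)-P_R(s).
$$
If $41\,d(R)<b(R)/8$, the set in question lies in $\{P_R>b(R)/8\}$, whose area is at most $CR^2d(R)/b(R)$ by Lemma \ref{weak}. Otherwise the same bound is trivial.

(c) Only case (b) needs an argument. Integrating the estimate against $R^{-3}dR$ up to $T$ shows that the integral of $(1+|s|^2)^{-1}$ over $\{U_Q\le c\}\cap D(0,T)$ is $O(\log b(T))$. This suffices, as $b(T)=O(\log T)$.
\end{proof}

The next lemma removes a thin exceptional set at the cost of an outer factor. It is essential that this factor depends only on the set and on $\eps$. The iteration in the proof is in the spirit of Domar \cite{Do57}.

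\begin{lem}\label{outer}
Let $A$ be thin and $\eps>0$. There is $O\in\OO$ such that every $F\in\BB$ with $|F(s)|\le\omega(x)$ on $\CC_+\setminus A$ satisfies
$$
|O(s)F(s)|\le e^{\eps x}\omega(x),\qquad(s\in\CC_+).
$$
\end{lem}

\begin{proof}
Thinness implies $|A\cap D(0,r)|=o(r^2)$ as $r\to\infty$. So, with $\delta=1/50$, the number
$$
r(s)=\sup\big(\{0\}\cup\{r>0:|A\cap D(s,r)|>\delta r^2\}\big)
$$
is finite. We first show that
\begin{equation}\label{growth}
\log|F(s)|\le\log\omega(x)+4r(s).
\end{equation}
Fix $s$. Let $u$ be the subharmonic lift of $U_F$ to $\RR^4$, let $\tilde A$ be the preimage of $A$, and let $p$ be a point lying over $s$. Denote by $S(r)$ the supremum of $(u-\log(2x/e))^+$ on the ball $B(p,r)$, where $x=\re s$ is fixed.

Let $r>r(s)$ and $q\in B(p,r)$. In $\RR^3$, a sphere meets a ball of radius $r$ in a set of area at most $4\pi r^2$. Hence $\tilde A\cap B(q,r)$ has volume at most
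$$
4\pi r^2\,|A\cap D(s,2r)|\le16\pi\delta r^4,
$$
which is less than a quarter of the volume $\pi^2r^4/2$ of $B(q,r)$. Almost everywhere on the rest of this ball, $u-\log(2x/e)\le\log(1+2r/x)\le2r/x$. The sub-mean value inequality gives
$$
S(r)\le\frac{2r}x+\frac14S(2r).
$$
Since $S(r)=O(\log r)$ at infinity, iteration yields $S(r)\le4r/x$. Letting $r$ decrease to $r(s)$ proves \eqref{growth}.

Now put $K=1+4/\eps$, $\delta'=\delta/(5K^2)$ and
$$
L(y)=\sup\big(\{0\}\cup\{r>0:|A\cap D(iy,r)|>\delta'r^2\}\big).
$$
This function is lower semicontinuous, locally bounded and $o(|y|)$ at infinity. For large $R$, apply Vitali's covering lemma to the discs $D(iy,L(y))$ with $R\le|y|\le2R$ and $L(y)>0$. It gives disjoint discs $D(iy_n,L(y_n))$ among them such that each of these $y$ satisfies $L(y)\le2L(y_n)$ and $|y-y_n|\le3L(y_n)$ for some $n$. Thus
$$
\int_{R\le|y|\le2R}L(y)\,dy\le12\sum_nL(y_n)^2\le\frac{12}{\delta'}\,\big|A\cap\{R/2\le|s|\le3R\}\big|.
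$$
Consequently $\int L(y)(1+y^2)^{-1}dy<\infty$. Let $O\in\OO$ have boundary modulus $e^{-4L}$.

If $4r(s)\le\eps x$, the conclusion follows from \eqref{growth}. Otherwise put $\ell=Kr(s)\ge x+r(s)$. For $|y'-y|\le\ell$, the disc $D(iy',2\ell)$ contains $D(s,r(s))$, so it meets $A$ in area at least $\delta r(s)^2>\delta'(2\ell)^2$. Hence $L(y')\ge2\ell$ on an interval whose harmonic measure at $s$ is at least $\frac12$. It follows that $-\log|O(s)|\ge4\ell\ge4r(s)$, and we use \eqref{growth} again.
\end{proof}

\subsection{A division theorem}

We now show that dividing by a function $Q$ leaves room for any exponential factor of type smaller than $\type Q$. The difficult case is that of infinite type.

\begin{prop}\label{division}
Let $Q\in\BB$ and let $c<\type Q$ be real.
\begin{enumerate}
\item[(a)] There is a thin set $A$ such that $e^{cx}|F(s)|\le\omega(x)$ on $\CC_+\setminus A$ whenever $F\in\BB$, $FQ\in\HH$ and $\|FQ\|\le1$.
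\item[(b)] There are $O\in\OO$ and $C>0$ such that, whenever $F$ and $FQ$ belong to $\HH$, so does $e^{cs}OF$, and
$$
\|e^{cs}OF\|\le C\,(\|F\|+\|FQ\|).
$$
\end{enumerate}
\end{prop}

\begin{proof}
(a) If $\type Q<\infty$, choose $c'\in(c,\type Q)$ and $x_0\ge1$ with $e^{(c'-c)x_0}\ge3$. By (H1) and Lemma \ref{lower}(a), we may take $A=\{U_Q\le c'\}\cup\{x\le x_0\}$.

Let $\type Q=\infty$, and keep the notation of Lemma \ref{lower}. Suppose that $x\ge1$ and $e^{cx}|F(s)|>\omega(x)$. For $r\ge x$ we then have $U_F^*(r+iy)\ge U_F(s)>\log x-1-c$. Lemma \ref{star}, applied to $FQ$, shows that $s$ lies in
$$
Z=\big\{s:\ x\ge1,\ \ U_Q^*(r+iy)\le c_1+\log(r/x)\ \text{ for all }r\ge x\big\},
$$
where $c_1=C_0+1+c$. This closed set does not depend on $F$, so it suffices to prove that it is thin. Write $Z_R=Z\cap\{R\le|s|\le2R\}$ for $R\ge4$.

We first show that $Z_R$ lies close to the imaginary axis. Let $s\in Z_R$ and $T=200R\ge64(1+|y|)$. For $r\ge T$, the quantity $r^2+|\zeta-iy|^2$ lies between $\frac12(r^2+|\zeta|^2)$ and $2(r^2+|\zeta|^2)$. Hence
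\begin{align*}
1-(1+|\zeta|^2)\,g^*(r+iy,\zeta)&=\frac{r^2+y^2-1-2y\eta}{r^2+|\zeta-iy|^2}\\
&\ge\frac{r^2}{4(r^2+|\zeta|^2)}-\frac{4|y||\zeta|}{T^2+|\zeta|^2}\ge\frac{r^2}{4(r+|\zeta|)^2}-\frac T{8(T+|\zeta|)}.
\end{align*}
Integrate against $dm(\zeta)$ and against the probability measure $Tr^{-2}dr$ on $(T,\infty)$. Since $s\in Z$, this gives
$$
a+\tfrac18b(T)\le\int_T^\infty U_Q^*(r+iy)\,\frac{T\,dr}{r^2}\le c_1+1+\log(T/x).
$$
As $b(T)\ge b(R)$, we conclude that $x\le CRe^{-b(R)/8}$ on $Z_R$.

Next we stretch $Z_R$ by the map $s\mapsto s'=b(R)x+iy$. If $R$ is large, then $x\le b(R)x\le R$ on $Z_R$. So $R\le|s'|\le4R$ and
$$
U_Q(s')\le U_Q^*(s')\le c_1+\log b(R)\le a+\tfrac14b(R).
$$
The map multiplies areas by $b(R)$, and Lemma \ref{lower}(b) gives
$$
\frac{|Z_R|}{R^3}\le C\,\frac{b'(R)}{b(R)^2}.
$$
The right-hand side is integrable at infinity. By Fubini's theorem, $Z$ is thin.

\smallskip

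(b) Choose $\eps>0$ with $c+2\eps<\type Q$. Let $A$ be given by (a) for $c+2\eps$, and let $O_1$ be given by Lemma \ref{outer} for $A$ and $\eps$. Assume that $\|F\|+\|FQ\|=1$. Then (a) applies to $O_FF$, and Lemma \ref{outer} applies to $e^{(c+2\eps)s}O_FF$. We obtain
$$
|e^{cs}O_1O_FF|\le e^{-\eps x}\omega(x)\quad\text{on }\CC_+.
$$
For $x\ge\frac14$, estimating the Poisson kernel by $1/(\pi x)$ gives
$$
-\log|O_F(s)|\le\frac1{\pi x}\int_\RR|F(i\eta)|^2\,d\eta\le8.
$$
The assertion follows from (H3), with $O=O_1/(1+s)$.
\end{proof}

This identifies the number \eqref{critical} as the supremum of the types that can occur.

\begin{cor}\label{existence}
Let $\nu$ be a divisor.
\begin{enumerate}
\item[(a)] For each real $c<\tau^*(\nu)$ there is $O\in\OO$ with $e^{cs}E_\nu O\in\HH$.
\item[(b)] If $F\in\HH\setminus\{0\}$ and $\nu_F\ge\nu$, then $\type(F/E_\nu)\le\tau^*(\nu)$.
\end{enumerate}
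\end{cor}

\begin{proof}
(a) Take $\eps>0$ with $c+2\eps<\tau^*(\nu)$. Lemma \ref{outer}, applied to $e^{(c+2\eps)s}E_\nu$, gives $O_1\in\OO$ with $|e^{cs}E_\nu O_1|\le e^{-\eps x}\omega(x)$ on $\CC_+$. By (H3) we may take $O=O_1/(1+s)$.

(b) After multiplying by a function in $\OO$, we may assume that $F\in\BB$ and $\|F\|\le1$. Now apply Proposition \ref{division}(a) to the factorization $F=E_\nu Q$, for each $c<\type Q$.
\end{proof}

\subsection{Proof of the main theorem}

The last ingredient is a version of the Carleman transform, the classical tool for problems on translation invariant subspaces. Boundary values of Cauchy transforms of annihilating measures are used in a related way in the index theorem of Aleman, Richter and Sundberg \cite{ARS}. Let
$$
\Sigma=\{s\in\CC_+:\operatorname{dist}(x,\tfrac12\mathbb Z)\ge\tfrac18\}.
$$
For a non-zero invariant subspace $M$, the measure $\nu_M$ is a divisor. By (H2) and \eqref{normalize}, both $\nu_M$ and $\tau_M$ may be computed using only $F\in M\cap\BB$.

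\begin{prop}\label{carleman}
Let $M\ne\{0\}$ be an invariant subspace of $\HH$, and suppose that $G\in\MM(\nu_M,\infty)\cap\BB$ does not belong to $M$. Then there are $Q\in\BB$ with $\type Q>0$ and a constant $C$ such that, for all $F\in M\cap\BB$,
\begin{enumerate}
\item[(a)] $|Q|\le C\,(1+\|F\|\,|G/F|)$ on $\Sigma$;
\item[(b)] $FQ\in\HH$ and $\|FQ\|\le C\|F\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\nu=\nu_M$ and choose $H\in M^\perp$ with $\langle G,H\rangle\ne0$. For $F\in\HH\cap\BB$ define
$$
J_F(s)=\int\frac{F(\zeta)\overline{H(\zeta)}}{\zeta-s}\,d\rho(\zeta),\qquad(s\in\CC\setminus\operatorname{supp}\rho).
$$
Then $|J_F|\le8\|F\|\|H\|$ on $\Sigma$. The lines $\xi=n/2$, $n\ge1$, contribute a function which is bounded and of class $H^2$ in the half-plane $\re s<\frac14$, by Minkowski's inequality. The line $\xi=0$ contributes the Cauchy integral of an $L^2$ function, since $|F|\le1$ there. Hence $J_F$ is of class $H^2$ in the left half-plane, and on the strip $0<x\le\frac14$ it is the sum of a bounded function and a function in $H^2(\CC_+)$. Its non-tangential limits on $i\RR$ from the left and from the right satisfy
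\begin{equation}\label{jump}
J_F^--J_F^+=F\overline H\quad\text{almost everywhere.}
\end{equation}
If $F\in M$, then $J_F$ vanishes in the left half-plane by (H2). On the other hand $J_G^-\ne0$, because $rJ_G(-r)\to\langle G,H\rangle$ as $r\to+\infty$.

For $F\in M\cap\BB$ put
$$
W_F(s)=F(s)J_G(s)-G(s)J_F(s)=\int\frac{F(s)G(\zeta)-G(s)F(\zeta)}{\zeta-s}\,\overline{H(\zeta)}\,d\rho(\zeta).
$$
The integrand is analytic in $s\in\CC_+$. On the lines $x=\frac14+\frac n2$ we estimate it by (H1) and $|\zeta-s|\ge\frac14$, and between consecutive lines by the maximum principle. This shows that $W_F$ is analytic on $\CC_+$ and that
\begin{equation}\label{West}
|W_F(s)|\le C\|F\|\,(1+x)\,\omega(x),\qquad(x\ge\tfrac14),
\end{equation}
with $C$ independent of $F$. By \eqref{jump}, the boundary values of $W_F/F$ are $J_G^++G\overline H=J_G^-$. By Privalov's uniqueness theorem, the meromorphic function
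$$
\Phi=W_F/F
$$
does not depend on $F$. It is not identically zero.

We claim that $\Phi\in\NN$. Fix $F\in M\cap\BB$. The functions $F$ and $G$ are bounded on the strip $0<x\le\frac14$. So there is $O_1\in\OO$ such that $O_1J_F$, $O_1J_G$ and $O_1W_F$ have modulus at most $1$ there, and $O_1W_F\in\BB$ by \eqref{West}. The function
$$
O_1W_F/E_\nu=(F/E_\nu)\,O_1J_G-(G/E_\nu)\,O_1J_F
$$
is bounded near each point of $i\RR$. It is analytic on $\CC_+$, because for $\rho$-almost every $\zeta$ the integrand defining $W_F$ vanishes at the zeros of $E_\nu$, with multiplicities. By (F2), $\nu_{W_F}\ge\nu$.

For any other $F_1\in M\cap\BB$ we have $W_FF_1=W_{F_1}F$, and hence $\nu_{W_F}+\nu_{F_1}\ge\nu+\nu_F$. Taking the infimum over $F_1$ gives $\nu_{W_F}\ge\nu_F$. Let $O_2\in\OO$ have boundary modulus $\min(1,1/|J_G^-|)$. Then $|O_1O_2W_F|\le|F|$ almost everywhere on $i\RR$, so $\mu_{O_1O_2W_F}\ge\mu_F$. By Proposition \ref{factorization}, $O_1O_2\Phi\in\BB$, which proves the claim.

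If $\type\Phi\le0$, then $\Phi\in H^2(\CC_+)$ by (F1). The non-zero function $J_G^-$ would then be the boundary value of $H^2$ functions in both half-planes, which is impossible. So we may choose $\eps$ with $0<\eps<\type\Phi$, and set
$$
Q(s)=\frac{e^{-\eps s}\,O_1(s)O_2(s)\Phi(s)}{1+s}.
$$
Then $Q\in\BB$ and $\type Q>0$. For every $F\in M\cap\BB$, (a) follows from $\Phi=J_G-(G/F)J_F$. Finally, $|FQ|\le e^{-\eps x}|W_F|/|1+s|$ on $\CC_+$ and $|FQ|\le|F|$ on $i\RR$, so (b) follows from \eqref{West} and (H3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\nu,\tau)$ be admissible. By Lemma \ref{closed}, $M=\MM(\nu,\tau)$ is a closed invariant subspace. By Corollary \ref{existence}(a), for each $c<\tau$ it contains a function $e^{cs}E_\nu O$ with $O\in\OO$. Hence $M\ne\{0\}$, $\nu_M=\nu$ and $\tau_M=\tau$. In particular, the map is injective.

Conversely, let $M\ne\{0\}$ be invariant, and put $\nu=\nu_M$ and $\tau=\tau_M$. This pair is admissible by Corollary \ref{existence}(b), and $M\subset\MM(\nu,\tau)$. We prove the reverse inclusion in two steps.

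\smallskip

\emph{Step 1: $\MM(\nu,c)\subset M$ for every real $c\le\tau$.} If not, then by \eqref{dense} some $G\in\MM(\nu,c)\cap\BB$ lies outside $M$. Let $Q$ be given by Proposition \ref{carleman}. Choose $\eps$ with $0<2\eps<\type Q$, and then $F\in M\cap\BB$ with $\type(F/E_\nu)>c-\eps$. By (F1), $|G/E_\nu|\le e^{cx}$. Lemma \ref{lower}(c), applied to $Q$ and to $F/E_\nu$, shows that
$$
|Q(s)|>e^{2\eps x}\quad\text{and}\quad|G(s)/F(s)|\le e^{\eps x}
$$
outside a set of density zero. None of the sets $\Sigma\cap\{x>x_0\}$ has density zero. So these inequalities hold at points of $\Sigma$ with $x$ arbitrarily large, contradicting Proposition \ref{carleman}(a).

\smallskip

\emph{Step 2: the case $\tau=\infty$.} Let $M_0=\bigcup_{c\in\RR}\MM(\nu,c)$, and let $M_1$ be its closure. By Step 1, $M_1\subset M$, so it suffices to prove that $M_1=\MM(\nu,\infty)$. By Corollary \ref{existence}(a), there is $F_0\in M_0\cap\BB$ with $\nu_{F_0}=\nu$. Hence $\nu_{M_1}=\nu$.

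Suppose that $M_1\ne\MM(\nu,\infty)$. By \eqref{dense}, Proposition \ref{carleman} applies to $M_1$ and provides a function $Q$. Fix $c$ with $0<c<\type Q$. By Propositions \ref{division}(b) and \ref{carleman}(b), there is $\Psi=e^{cs}O$, with $O\in\OO$, such that
$$
\Psi F\in\HH\quad\text{and}\quad\|\Psi F\|\le C\|F\|,\qquad(F\in M_0\cap\BB).
$$
Multiplication by $\Psi$ preserves divisors and raises types by the finite amount $c$. It therefore maps $M_0\cap\BB$ into itself, and the inequality can be iterated:
$$
|\Psi(s)|^n\,|F_0(s)|\le C^n\,\Gamma(2x)^{1/2}\,\|F_0\|,\qquad(n\ge1,\ s\in\CC_+).
$$
It follows that $|\Psi|\le C$ on $\CC_+$. This is impossible, since $\type\Psi=c>0$.
\end{proof}

The order of the lattice can be read from the parameters.

\begin{cor}
For admissible pairs, $\MM(\nu_1,\tau_1)\subset\MM(\nu_2,\tau_2)$ if and only if
$$
\nu_1\ge\nu_2\qquad\text{and}\qquad\tau_1+\int\frac{d(\nu_1-\nu_2)(\zeta)}{1+|\zeta|^2}\le\tau_2 .
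$$
\end{cor}

\begin{proof}
By Theorem \ref{main}, the inclusion forces $\nu_1\ge\nu_2$. When $\nu_1\ge\nu_2$, every non-zero $F\in\MM(\nu_1,\tau_1)$ satisfies $\type(F/E_{\nu_2})=\type(F/E_{\nu_1})+m_{\nu_1-\nu_2}(\infty)$. Take the supremum over $F$.
\end{proof}

\section{Shift semigroups, cyclic vectors and zero sequences}\label{sec3}

Let $w(u)=e^{-2(e^u-1)}$. In \cite[Section 2]{GP} a map $\mathfrak F:H^2(\DD)\to L^2(\RR,w\,du)$, unitary up to a constant factor, is constructed, and the following are shown to be equivalent for a closed subspace $M$ of $H^2(\DD)$: $M$ is invariant under $\mathcal C$; $M^\perp$ is invariant under composition with every $\varphi_t$; $\mathfrak FM^\perp$ is invariant under all right shifts. The map $\mathfrak F$ sends $\Gamma(\lambda+\frac12)(1-z)^{\lambda-1/2}$ to a fixed multiple of $2^\lambda e^{\lambda u}$ (compare \cite[Section 3]{GPR}). So $\KK\mathfrak F^{-1}$ is a constant multiple of the transform
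$$
\widehat h(s)=2^s\int_\RR h(u)e^{su}w(u)\,du ,
$$
and Theorem \ref{main} gives the following.

\begin{cor}
The proper closed subspaces of $L^2(\RR,w\,du)$ invariant under all right shifts are exactly the spaces $\{h:\widehat h\in\MM(\nu,\tau)\}^\perp$, with $(\nu,\tau)$ admissible. The proper closed subspaces of $H^2(\DD)$ invariant under composition with every $\varphi_t$ are exactly the spaces $(\KK^{-1}\MM(\nu,\tau))^\perp$. In both lists each subspace occurs once.
\end{cor}

\begin{rem}
The subspaces of finite codimension found in \cite{GP} correspond to the pairs $(\nu,\infty)$ with $\Lambda$ finite and $\sigma=0$. The model space associated with $\exp(\alpha\frac{z+1}{z-1})$ corresponds to $(0,\log2\alpha)$. Thus the non-zero invariant subspaces contained in such model spaces, described in \cite{GPR}, are those for which $m_\nu(\infty)$ and $\tau$ are both finite.
\end{rem}

Next we consider cyclic vectors.

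\begin{thm}
Let $f\in H^2(\DD)\setminus\{0\}$ and $F=\KK f$. The closed invariant subspace of $\mathcal C$ generated by $f$ corresponds to the pair $(\nu_F,\type(F/E_{\nu_F}))$. In particular, $f$ is cyclic for $\mathcal C$ if and only if $F$ has no zeros in $\CC_+$, has no singular measure on $i\RR$, and
\begin{equation}\label{logint}
\int_\RR\frac{\log|F(iy)|}{1+y^2}\,dy=-\infty .
\end{equation}
\end{thm}

\begin{proof}
Let $(\nu,\tau)$ be the stated pair. The invariant subspace $M$ generated by $F$ satisfies $F\in M\subset\MM(\nu,\tau)$, so $\nu_M=\nu$ and $\tau_M=\tau$. The whole space corresponds to $(0,\infty)$, since $\tau^*(0)=\infty$. By Proposition \ref{factorization}, $\tau=\infty$ exactly when \eqref{logint} holds.
\end{proof}

For instance, $\KK1=\Gamma(s+\frac12)$ and $|\Gamma(\frac12+iy)|^2=\pi/\cosh\pi y$, in agreement with the cyclicity of the constant function proved in \cite{KT71}.

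\smallskip

Now let $\Lambda$ be any sequence in $\CC_+$, in which $\lambda$ occurs $n_\lambda<\infty$ times. Put $\nu_\Lambda=\sum_{\lambda\in\Lambda}2(\re\lambda)\delta_\lambda$ and
$$
\mathcal E_\Lambda=\{(1-z)^{\bar\lambda-1/2}\log^j(1-z):\ \lambda\in\Lambda,\ 0\le j<n_\lambda\}.
$$
The finite-dimensional invariant subspaces of $\mathcal C^*$ are the spans of the finite systems of this form \cite{GP, GPR}.

\begin{thm}\label{zeros}
The following are equivalent:
\begin{enumerate}
\item[(a)] $\mathcal E_\Lambda$ is not complete in $H^2(\DD)$;
\item[(b)] $\Lambda$ is exactly the zero sequence of a non-zero function in $\HH$;
\item[(c)] $\nu_\Lambda$ is a divisor and $\tau^*(\nu_\Lambda)>-\infty$.
\end{enumerate}
Moreover, for an admissible pair $(\nu,\tau)$, the space $(\KK^{-1}\MM(\nu,\tau))^\perp$ is the closed span of the root vectors of $\mathcal C^*$ that it contains if and only if $\nu(i\RR)=0$ and $\tau=\tau^*(\nu)$.
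\end{thm}

\begin{proof}
A function $f$ is orthogonal to $\mathcal E_\Lambda$ exactly when $\KK f$ vanishes on $\Lambda$, with multiplicities. So (b) implies (a). If (a) holds, then $\nu_\Lambda\le\nu_F$ for some non-zero $F\in\HH$, and (c) follows from Corollary \ref{existence}(b). Corollary \ref{existence}(a) shows that (c) implies (b). When these conditions hold,
$$
\KK(\mathcal E_\Lambda^\perp)=\MM(\nu_\Lambda,\infty)=\MM(\nu_\Lambda,\tau^*(\nu_\Lambda)).
$$
The last assertion now follows from the uniqueness in Theorem \ref{main}.
\end{proof}

\subsection{Final remarks on the critical type}

Except at one density, $\tau^*(\nu)$ is determined by the growth of $m_\nu$ alone.

\begin{prop}
Let $\nu$ be a divisor and $\kappa=\limsup_{R\to\infty}m_\nu(R)/\log R$. If $\kappa<1$, then $\tau^*(\nu)=+\infty$. If $\kappa>1$, then $\tau^*(\nu)=-\infty$.
\end{prop}

\begin{proof}
Let $\kappa<\kappa'<1$. For $|s|\ge1$, \eqref{kbounds} gives
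$$
U_{E_\nu}(s)\le2|s|\int_{2|s|}^\infty\frac{m_\nu(r)}{r^2}\,dr\le\kappa'\log|s|+C.
$$
Outside the unit disc, each set in \eqref{critical} therefore lies in a region $x\le C|s|^{\kappa'}$, which is thin.

If $\tau^*(\nu)>-\infty$, there is $F\in\HH\cap\BB$ with $\|F\|\le1$ and $\mu_F\ge\nu$. For $r\ge1$ and $\eps>0$, Lemma \ref{star} gives
$$
\log r+C_0\ge U_F^*(r)\ge a_F+\frac{r^2-1}{(1+\eps^2)r^2}\,m_\nu(\eps r).
$$
Hence $\kappa\le1$.
\end{proof}

For positive sequences the criterion reduces to a classical one.

\begin{ex}
Let $\Lambda\subset(0,\infty)$, and suppose that $\nu=\nu_\Lambda$ is a divisor. Then $U^*_{E_\nu}(s)=\psi(|s|)$, where
$$
\psi(r)=\sum_{\lambda\in\Lambda}\Big(\frac{2\lambda}{1+\lambda^2}-\frac{2\lambda}{r^2+\lambda^2}\Big).
$$
For any $K>0$, the set $A_K=\{x<Ke^{\psi(|s|)}\}$ is thin if and only if $\int_1^\infty\min(1,e^{\psi(r)}/r)\,dr/r<\infty$. Since $\psi$ is non-decreasing, this is equivalent to
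\begin{equation}\label{fuchs}
\int_1^\infty\frac{e^{\psi(r)}}{r^2}\,dr<\infty .
\end{equation}
As $U_{E_\nu}\le U^*_{E_\nu}$, condition \eqref{fuchs} gives $\tau^*(\nu)=+\infty$. Conversely, if $\tau^*(\nu)>-\infty$, then $\|e^{cs}E_\nu O\|\le1$ for some $c\in\RR$ and $O\in\OO$. By Lemma \ref{star}, $\psi(|s|)+c+U_O(s)\le\log x+C_0$ for $x\ge1$. The set $\{U_O\le-1\}$ is thin by Lemma \ref{lower}(a), so $A_K$ is thin for small $K$.

Thus $\mathcal E_\Lambda$ is incomplete exactly when \eqref{fuchs} holds. For a separated sequence, $\psi(r)=2\sum_{\lambda<r}1/\lambda+O(1)$, and this is the condition of Fuchs \cite{Fu}.
\end{ex}

Finally, the critical type can be finite, so the bound $\tau\le\tau^*(\nu)$ in Theorem \ref{main} cannot be replaced by a condition on $\nu$ alone.

\begin{ex}
Let $\nu=\sum_{n\in\mathbb Z}\frac12|n|\,\delta_{in}$, and compare it with the measure $\mu=\frac12|\eta|\,d\eta$ on $i\RR$, for which $E_\mu(s)=s^s$. For $x\ge1$, the function
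$$
\eta\mapsto\frac{|\eta|}2\Big(\frac1{1+\eta^2}-\frac1{x^2+(y-\eta)^2}\Big)
$$
has total variation $O(1+|y|/x^2)$. This bounds the difference between its sum over the integers and its integral. Writing $\theta=\arg s$, we obtain
$$
U_{E_\nu}(s)-\log x=-\log\cos\theta-\theta\tan\theta+O\Big(1+\frac{|\tan\theta|}x\Big),\qquad(x\ge1).
$$
The right-hand side is bounded above on a half-plane $x\ge x_0$, and bounded below for $|\theta|\le\pi/4$. Hence $\tau^*(\nu)$ is finite.
\end{ex}

\begin{thebibliography}{99}

\bibitem{ARS} A. Aleman, S. Richter and C. Sundberg, \emph{Nontangential limits in $\mathcal P^t(\mu)$-spaces and the index of invariant subspaces}, Ann. of Math. (2) 169 (2009), 449--490.

\bibitem{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical Potential Theory}, Springer, London, 2001.

\bibitem{BGRS1} A. Belli, U. Gul, W. T. Ross and A. G. Siskakis, \emph{The Ces\`aro operator on $L^2(0,1)$}, arXiv:2604.19691.

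\bibitem{BGRS2} A. Belli, U. Gul, W. T. Ross and A. G. Siskakis, \emph{The Ces\`aro operator is cyclic on $H^p$}, arXiv:2609.15911.

\bibitem{Be} A. Beurling, \emph{A minimum principle for positive harmonic functions}, Ann. Acad. Sci. Fenn. Ser. A I 372 (1965).

\bibitem{BHS} A. Brown, P. R. Halmos and A. L. Shields, \emph{Ces\`aro operators}, Acta Sci. Math. (Szeged) 26 (1965), 125--137.

\bibitem{Di} V. Dilnyi, \emph{On cyclic functions in weighted Hardy spaces}, Zh. Mat. Fiz. Anal. Geom. 7 (2011), 19--33.

\bibitem{Do57} Y. Domar, \emph{On the existence of a largest subharmonic minorant of a given function}, Ark. Mat. 3 (1957), 429--440.

\bibitem{Do83} Y. Domar, \emph{Extensions of the Titchmarsh convolution theorem with applications in the theory of invariant subspaces}, Proc. London Math. Soc. (3) 46 (1983), 288--300.

\bibitem{Fu} W. H. J. Fuchs, \emph{On the closure of $\{e^{-t}t^{a_\nu}\}$}, Proc. Cambridge Philos. Soc. 42 (1946), 91--105.

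\bibitem{GP} E. A. Gallardo-Guti\'errez and J. R. Partington, \emph{Insights on the Ces\`aro operator: shift semigroups and invariant subspaces}, arXiv:2206.11882.

\bibitem{GPR} E. A. Gallardo-Guti\'errez, J. R. Partington and W. T. Ross, \emph{Invariant subspaces of the Ces\`aro operator}, arXiv:2307.06923.

\bibitem{Ga} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, New York, 1981.

\bibitem{Go} N. V. Govorov, \emph{Riemann's Boundary Problem with Infinite Index}, Birkh\"auser, Basel, 1994.

\bibitem{KT71} T. L. Kriete and D. Trutt, \emph{The Ces\`aro operator in $\ell^2$ is subnormal}, Amer. J. Math. 93 (1971), 215--225.

\bibitem{KT74} T. L. Kriete and D. Trutt, \emph{On the Ces\`aro operator}, Indiana Univ. Math. J. 24 (1974), 197--214.

\bibitem{Ku} \"U. Kuran, \emph{Study of superharmonic functions in $\RR^n\times(0,+\infty)$ by a passage to $\RR^{n+3}$}, Proc. London Math. Soc. (3) 20 (1970), 276--302.

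\bibitem{Li} Y. Liang, \emph{Almost invariant subspaces of the Ces\`aro operator and nearly invariant semigroup models}, arXiv:2611.39312.

\bibitem{MRR} C. Markett, M. Rosenblum and J. Rovnyak, \emph{A Plancherel theory for Newton spaces}, Integral Equations Operator Theory 9 (1986), 831--862.

\bibitem{Sj} P. Sj\"ogren, \emph{Weak $L_1$ characterizations of Poisson integrals, Green potentials and $H^p$ spaces}, Trans. Amer. Math. Soc. 233 (1977), 179--196.

\bibitem{VD} B. V. Vinnitskii and V. N. Dilnyi, \emph{A generalization of the Beurling--Lax theorem}, Math. Notes 79 (2006), 335--341.

\end{thebibliography}

\end{document}
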